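\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{Scal}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\cl}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}

\title{\bf Complete Ricci flows from weakly PIC1 four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\parskip=6pt

\begin{abstract}
A conjecture of Topping asserts that every complete manifold that is weakly PIC1 is the initial data of a complete Ricci flow, however large its curvature and however collapsed it may be at infinity. There are two obstacles: one has to find approximating flows, and one has to stop their limit from losing completeness. In this paper we overcome both in dimension four, and so prove the conjecture there. In higher dimensions we prove it when the Busemann function is proper and the curvature is PIC1 at one point.
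\end{abstract}

\section{Introduction}

\subsection{Existence, and the completeness of limits}

To start the Ricci flow from a complete metric of unbounded curvature, one normally flows a sequence of better metrics and takes a limit, with curvature estimates that are only local. Topping \cite{Tcpt} discovered that such a limit need not be complete: a cusp can contract, bringing in points from infinity. He has conjectured that a complete flow nevertheless exists under the following curvature condition; see \cite{TPIC1}.

Extend the metric $g$ complex bilinearly, and call a complex vector $z$ \emph{null} if $g(z,z)=0$. Write $\Rm[\om]:=\Rm(\om,\bar\om)$ for complex bivectors $\om$. A metric is \emph{WPIC1} (weakly PIC1) if
$$\Rm[z\wedge w]\geq 0\qquad\text{whenever } g(z,z)=g(z,w)=0,$$
and \emph{PIC1} if the inequality is strict for $z\wedge w\neq0$. It is \emph{PIC} if strict inequality holds on \emph{isotropic} planes, meaning those for which also $g(w,w)=0$. Nonnegative complex sectional curvature and 2-nonnegative curvature operator each imply WPIC1. In turn, WPIC1 implies that the sectional curvatures satisfy
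\begin{equation}\label{K2}
K(v,e_1)+K(v,e_2)\geq0\qquad\text{for orthonormal }v,e_1,e_2,
\end{equation}
and hence that $0\leq\Ric\leq\frac12\Sc\, g$ in dimensions $n\geq4$.

\begin{thm}[Main Theorem]\label{main}
Let $(M,g_0)$ be a complete connected WPIC1 manifold of dimension four. Then there exist $T>0$ and a smooth Ricci flow $g(t)$ on $M$, for $t\in[0,T]$, such that $g(0)=g_0$ and every $g(t)$ is complete and WPIC1.
\end{thm}

The earlier existence theorems for WPIC1 manifolds each need a further hypothesis. It can be bounded curvature (Shi \cite{Shi}), nonnegative complex sectional curvature (Cabezas-Rivas and Wilking \cite{CW}), a uniform lower bound on the volume of unit balls (Hochard \cite{Ho} and Lai \cite{Lai1}, following \cite{BCW,ST}; see also He and Lee \cite{HL}), or pinching (Lee and Topping \cite{LT}). In dimension three, where WPIC1 means $\Ric\geq0$, Lai \cite{Lai2} used flows through singularities to produce a solution with no further hypothesis, but that work leaves open its completeness.

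Part of our argument works in all dimensions $n\geq4$. Fix $p\in M$, write $V(R)$ for the volume of $B(p,R)$, and consider the Busemann function
$$\hat b(x):=\lim_{R\to\infty}\big(R-d(x,\partial B(p,R))\big).$$

\begin{thm}\label{higher}
Let $(M,g_0)$ be a complete noncompact WPIC1 manifold of dimension $n\geq4$ that is PIC1 at some point. Suppose that
\begin{equation}\label{proper}
\min_{\partial B(p,R_k)}\hat b\to\infty\qquad\text{for some sequence }R_k\to\infty .
\end{equation}
Then the conclusion of Theorem \ref{main} holds.
\end{thm}

Condition \eqref{proper} holds when the sectional curvature is nonnegative. By a theorem of Chen and Ma \cite[Theorem 1.10]{CM}, it also holds whenever $\Ric\geq0$ and $\liminf_{R\to\infty} V(R)/R^2<\infty$. However, examples of Xue, described in \cite{CM}, show that $\hat b$ need not be proper even when the curvature operator is 2-positive. We do not settle the conjecture for $n\geq5$, and we do not treat $n=3$.

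\subsection{An inflating sphere -- the idea of the construction}

Cabezas-Rivas and Wilking obtain their approximating flows by doubling large convex sets. Under \eqref{K2} the most one can hope for is a domain whose boundary is \emph{two-convex}, meaning that the two smallest principal curvatures have nonnegative sum. Doubling such a domain destroys the WPIC1 condition.

Instead we attach a small two-sphere to each point of the domain, and collapse these spheres over the boundary. The result is a closed PIC manifold $N$ of dimension $n+2$, which can be flowed through singularities. Far from the boundary the flow is almost a product with a round sphere, and as observed by Brendle \cite{Br08}, this forces the other factor to be almost WPIC1.

The sphere must start out small compared with the curvature scale of $g_0$, and would disappear almost at once. The point is that \emph{while the sphere shrinks, the other factor improves enough to support a larger sphere than the one we started with.} We may therefore stop the flow, inflate the sphere, and close up $N$ again a little further in. At time $t$ the sphere then has radius of order $\sqrt t$, and the boundary has moved a distance of order $\sqrt t$, whatever the size of the curvature near it.

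Two tasks remain when \eqref{proper} fails, in which case $V(R)/R^2\to\infty$. We must find two-convex domains, and we must rule out the contracting cusps of \cite{Tcpt}. In dimension four this growth is just enough for both.

\subsection{Flowing through singularities}

Our main external input is the following.

\begin{thm}\label{singular}
Let $N$ be a closed PIC manifold of dimension at least five with free fundamental group. Then $N$ is the initial slice of a smooth Ricci flow spacetime, to which the action of the isometry group of $N$ extends, with the following properties over each bounded time interval.
\begin{enumerate}
\item The slices are PIC, and $\Sc$ is a proper function on the spacetime.
\item Where $\Sc$ is large, the isotropic curvatures are at least $\theta\,\Sc$ for some $\theta>0$, and $|\na\Sc|\leq C\,\Sc^{3/2}$. The sectional curvatures are at least $-o(\Sc)$ as $\Sc\to\infty$.
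\end{enumerate}
\end{thm}

This statement combines several works. Ricci flow with surgery, with these pinching and derivative estimates, was constructed by Brendle \cite{Br19} in dimensions at least twelve, and is now available in all dimensions at least five by Brendle and Tsiamis \cite{BT}. Freeness of the fundamental group excludes nontrivial incompressible space forms. Letting the surgery scale tend to zero, as in Kleiner and Lott \cite{KL}, gives the spacetime. Its uniqueness, and hence its symmetry, is Haslhofer's extension \cite{Ha} to higher dimensions of the theorem of Bamler and Kleiner \cite{BK}.

In Section \ref{construct} we build a possibly incomplete Ricci flow from a sequence of two-convex domains. In Section \ref{domains} we find the domains. In Section \ref{complete} we establish completeness and prove Theorems \ref{main} and \ref{higher}. Two auxiliary lemmas are proved in the appendices.

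\section{Construction of the flow}\label{construct}

For a symmetric two-tensor $h$ we write $h[z]:=h(z,\bar z)$. We write $h\succeq0$ if $h[z]\geq0$ for all null $z$, or equivalently if the two smallest eigenvalues of $h$ have nonnegative sum. The strict version is $h\succ0$. A function $\phi$ is \emph{two-convex} if $\na^2\phi\succeq0$. Norms of complex vectors are Hermitian.

If $h\succeq0$, then for each complex vector $x$ there is a real unit vector $e$ with
\begin{equation}\label{elem}
h[x]\geq|g(x,x)|\,h(e,e)\qquad\text{and}\qquad |g(x,x)|^{1/2}|he|\leq|hx| .
\end{equation}
Indeed, after a change of phase, $x=se+is'e'$ with $e,e'$ orthonormal and $s\geq s'\geq0$.

The singular part of the Hessian of a semiconvex function is nonnegative. If such a function is two-convex almost everywhere, it can therefore be mollified, as in \cite{GW}, with arbitrarily small loss in its two-convexity and in any continuous bound for its gradient.

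\subsection{The limit to be extracted}

\begin{prop}\label{limit}
Let $(M,g_0)$ be complete, of dimension $n\geq4$. Suppose we have compact sets $\Om_i\subset M$, PIC1 metrics $g_i$ near $\Om_i$ converging smoothly locally to $g_0$, smooth functions $\phi_i$ that are strictly two-convex on $\Om_i$ with respect to $g_i$, and radii $r_i\to\infty$, such that
$$\overline B_{g_i}(p,r_i)\subset\Om_i\qquad\text{and}\qquad\max_{\overline B_{g_i}(p,r_i)}\phi_i<\min_{\partial\Om_i}\phi_i .$$
Then there exist $T>0$, a smooth WPIC1 Ricci flow $g(t)$ on $M\times[0,T]$ with $g(0)=g_0$, and a continuous family of distances $d_t$ on $M$ such that, with $C=C(n)$:
\begin{enumerate}
\item $d_0=d_{g_0}$, $d_t\leq d_{g(t)}$, and $d_t$ is nonincreasing in $t$;
\item $(\partial_t-\Delta_x-\Delta_y)d_t^2(x,y)\geq-C$ weakly;
\item for $t>0$, $(M,g(t))$ is an open subset of a complete WPIC1 manifold with sectional curvature at least $-C/t$;
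\item $d_t(p,x)\geq\liminf_i\big(r_i-d_{g_i}(x,\partial\Om_i)\big)-C$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Warped products}

Consider $g+f^2\ga$, where $\ga$ is the round metric of curvature $\ka$ on $S^2$. Its curvature operator is
\begin{equation}\label{warp}
\Rm+E(h)+aP,\qquad h:=-\frac{\na^2f}{f},\qquad a:=\frac{\ka-|\na f|^2}{f^2}.
\end{equation}
Here $\Rm$ is the curvature of $g$, the operator $E(h)$ sends $x\wedge\theta$ to $hx\wedge\theta$ for horizontal $x$ and vertical $\theta$, and $P$ is the projection onto the vertical bivector.

Let $\theta_1,\theta_2$ be a vertical orthonormal frame and put $\zeta=(\theta_1+i\theta_2)/\sqrt2$. An isotropic plane $\om$ with $P[\om]\neq0$ can be written $(z+\zeta)\wedge(w+\bar\zeta)$, where $z,w$ are horizontal and null and $g(z,w)=-1$. On it, \eqref{warp} takes the value
\begin{equation}\label{value}
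\Rm[z\wedge w]+h[z]+h[w]+a .
\end{equation}
Every other isotropic plane is $z\wedge(w+\theta)$, with $\theta$ vertical, $g(z,z)=g(z,w)=0$ and $w+\theta$ null. There the value is $\Rm[z\wedge w]+|\theta|^2h[z]$.

Thus if a tensor of the form $\Rm+E(h)+aP$ is PIC, then $h\succ0$, and it remains PIC when we increase $a$, or increase $h$ in the sense of $\succeq$. Testing it on $(y+c\theta_1)\wedge(\nu+i\theta_2)$ with $c^2=-g(y,y)$ gives
\begin{equation}\label{star}
\Rm[y\wedge\nu]+h[y]+|g(y,y)|\big(h(\nu,\nu)+a\big)\geq0
\end{equation}
for every real unit $\nu$ and complex $y\perp\nu$.

Inequality \eqref{star} is suited to distances measured in the metric $f^2g$. Let $\rho$ be such a distance, so that $\na\rho=f\nu$ for a unit vector $\nu$, and $\na^2\rho(\nu,\cdot)=df$. Put $A:=-f^{-1}\na^2\rho$ on $\nu^\perp$. Differentiate $|\na\rho|^2=f^2$ twice, and transport $y\perp\nu$ along the integral curves of $\nu$ by the normal connection. With a prime denoting the derivative by $g$-arclength, we obtain
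\begin{equation}\label{riccati}
(fA[y])'=f\big(|Ay|^2+\Rm[y\wedge\nu]+h[y]\big)+2f^{-1}|df(y)|^2 .
\end{equation}

Under Ricci flow, in an evolving orthonormal frame, the curvature operator satisfies $\Box\Rm=2Q(\Rm)$, where $\Box$ is the heat operator and $Q(S)=S^2+S^\#$. The proof of Wilking's theorem \cite{W} shows that if $S$ is nonnegative on all isotropic planes, and vanishes on one such plane $\om$, then $S^\#[\om]\geq0$. Therefore
\begin{equation}\label{wilking}
Q(S)[\om]\geq|S\om|^2 .
\end{equation}
The same holds for the planes that define WPIC1. The following lemma will give us room to inflate. It is a relative of the estimate behind \cite[Lemma 4.2]{BCW}.

\begin{lemma}\label{gain}
Suppose $S=\Rm+E(h)+\hat aP$, with $\hat a>0$, is nonnegative on isotropic planes and vanishes on the isotropic plane $\om$. Then $|S\om|^2\geq\frac{17}{16}\hat a^2P[\om]$.
\end{lemma}

\begin{proof}
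We may take $\om=(z+\zeta)\wedge(w+\bar\zeta)$ as above, with $|z|\geq|w|$, so that $|z|\geq1$. Then $P[\om]=1$ and $|S\om|^2=\hat a^2+m^2$, where $m^2=|\Rm(z\wedge w)|^2+|hz|^2+|hw|^2$. Replacing $(z,w)$ by $(sz,w/s)$ in \eqref{value} shows that $h[z]=h[w]$.

Let $y=-\bar z/|z|^2+cz$, where $c=-g(\bar z,w)/|z|^2$. Then $|c|\leq1$, $g(y,w)=0$ and $g(y,z)=-1$. Hence $(z+\zeta)\wedge(y+\bar\zeta)$ is tangent at $\om$ to the cone of isotropic bivectors, and the first variation gives
$$0=\Rm(z\wedge y,\overline{z\wedge w})+h[z]+h(y,\bar w)+\hat a .$$
Since $|z\wedge y|=1$, this implies $\hat a\leq2m+|h(z,\bar w)|-h[z]$. For a suitable phase, $x=z-e^{i\varphi}w$ satisfies $h[x]=2h[z]-2|h(z,\bar w)|$ and $|g(x,x)|=2$. By \eqref{elem}, $h[x]\geq-2\sqrt2\,m$. Thus $\hat a\leq4m$.
\end{proof}

\subsection{One stage of the flow}

By a \emph{$\ka$-configuration} we mean a smooth closed PIC manifold $N$, with free fundamental group, obtained from a warped product $g+f^2\ga$ over a compact manifold with boundary by collapsing the spheres over the boundary. We require $0\leq f<1$ and $a\geq\ka$. With $q:=1-f^2$, the last condition says that $|\na f|^2\leq\ka q$.

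We let $\ga$ evolve by its own Ricci flow, so that $\ka'=2\ka^2$. The Ricci flow of $g+f^2\ga$ then reads
\begin{equation}\label{system}
\partial_tg=-2\Ric-4h,\qquad\partial_t\log f=\ka-a-\tr h .
\end{equation}
Put $\cl:=\partial_t-\Delta_g$, $X:=|\na f|^2$ and $Y:=X-\ka q=f^2(\ka-a)$. Then $\cl f=Y/f$, and Bochner's formula gives
\begin{equation}\label{evol}
\cl q=2\ka q,\qquad \cl X-4\ka X=\cl Y-4\ka Y=-2f^{-2}XY-2|\na^2f|^2 .
\end{equation}

\begin{lemma}\label{stage}
There exist universal $\de,\eta_0\in(0,\frac1{100})$ and $\alpha\in(\frac12,1)$ as follows. From any $1$-configuration, \eqref{system} has a solution for $t\in[0,\de]$, defined on a decreasing family of open subsets of the base, such that $\{f\geq c\}$ is compact in spacetime for each $c>0$, and:
\begin{enumerate}
\item the warped product is PIC, $q>0$, $a\geq\ka$, and both $f$ and $f^5g$ are nonincreasing in time;
\item $|\na f|^2\leq q^{3/2}/t$;
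\item at $t=\de$, the tensor $\Rm+E(h)+\alpha^2P$ is PIC wherever $q\leq\eta_0$.
\end{enumerate}
\end{lemma}

We stress that none of these constants depends on the curvature of $g$.

\begin{proof}
Apply Theorem \ref{singular}. The group $O(3)$ acts on the spacetime with principal isotropy $O(2)$. Away from the fixed points, where we set $f=0$, the metric is therefore locally a warped product solving \eqref{system}.

We first claim that $f^2\Sc$ is bounded. Otherwise take points at which it tends to infinity, and consider the balls of radius $c\,\Sc^{-1/2}$ about them, on each of which $\Sc$ is comparable to its central value. Since $|\na\log f|^2=\ka f^{-2}-a\leq\ka f^{-2}+o(\Sc)$, we find that $|\na\log f|^2=o(\Sc)$ throughout these balls. But there
$$-\Delta_N\log f=\tr h-|\na\log f|^2\geq c\,\theta\,\Sc,$$
and integrating against a cut-off function gives a contradiction. It follows that $f\to0$ and $\limsup Y\leq0$ as $\Sc\to\infty$. In particular, $\{f\geq c\}$ is compact.

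Since $Y=0$ and $q=1$ at the fixed points, the maximum principle and \eqref{evol} now give $Y\leq0$ and $q>0$. Hence $\partial_t\log f\leq-\tr h<0$, and each worldline on which $f>0$ extends back to time zero. For a unit vector $\nu$, \eqref{star} gives $\Ric(\nu,\nu)+\tr h-h(\nu,\nu)\geq0$, while $h\succeq0$ and $n\geq4$ give $h(\nu,\nu)\geq-\frac12\tr h$. Therefore $\partial_tg\leq5(\tr h)g$. This proves Part 1.

For Part 2, consider a first point at which $X=q^{3/2}/t$. There $\sqrt q\leq\ka t\leq2\de$, because $X\leq\ka q$. Equality of gradients gives $2|\na^2f|^2\geq|\na X|^2/(2X)=\frac92f^2q/t^2$, and so by \eqref{evol},
$$\cl\big(X-q^{3/2}/t\big)\leq\frac q{t^2}\Big((3\ka t+1)\sqrt q-\frac32f^2\Big)<0,$$
which is impossible.

For Part 3, put
$$b:=\tfrac{21}{10}t-q,\qquad\hat a:=a-b,\qquad S:=\Rm+E(h)+\hat aP .$$
We claim that $S$ remains PIC. This is clear where $b\leq0$. On the compact set $\{b\geq0\}$ we have $q,b\leq3\de$ and $\hat a\geq1-3\de$. Writing $v=\log f$, one computes
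$$\Delta_NP=-4|\na v|^2P+2E(dv\otimes dv),\qquad Q(S+bP)-Q(S)=(2ab-b^2)P+bE(h).$$
Also $P$ is parallel in horizontal directions. With $\Box$ the heat operator of $N$, this gives
$$\Box S=2Q(S)+\big(4ab-2b^2-4b|\na v|^2-\Box b\big)P+2b\,E(h+dv\otimes dv).$$
Moreover $\Box q=2\ka q+4X\geq0$, so $\Box b\leq\frac{21}{10}$. At a first isotropic zero $\om$ of $S$ we have $b>0$ and $P[\om]>0$. By \eqref{wilking} and Lemma \ref{gain},
$$0\geq(\Box S)[\om]\geq\Big(2a^2+\tfrac18\hat a^2-4b|\na v|^2-\tfrac{21}{10}\Big)P[\om]\geq\Big(\tfrac18-\tfrac1{10}-C\de\Big)P[\om].$$
For small $\de$ this is a contradiction. Finally, at $t=\de$,
$$\hat a\leq\frac1{(1-2\de)(1-q)}-\frac{21}{10}\de+q\leq1-\frac\de{20}=:\alpha^2$$
for $q\leq\eta_0$, provided first $\de$ and then $\eta_0$ are small.
\end{proof}

\subsection{Inflating the sphere}

\begin{lemma}\label{inflate}
There exist universal $\la,\eta\in(0,1)$ and $C<\infty$ as follows. Let $(g,f)$ be the solution from Lemma \ref{stage} at time $\de$, and suppose that some point has distance at least $C$ from $\{q\geq\eta\}$. Then there is a $\la$-configuration, over a subset of the base, with the same $g$ and $f$ at all such points. The new $f$ is nowhere larger than the old one, and $g$ is unchanged wherever the new $f$ is at least $\frac12$.
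\end{lemma}

\begin{proof}
Fix $\alpha<\beta<\sqrt\la<1$. We write $o(1)$ for quantities that are small when $\eta<\eta_0/2$ is small and a constant $L$ is large. Let $U=\{q\leq\eta'\}$ for a regular value $\eta'\in[\eta,2\eta]$, and let $\rho$ be the distance to $\partial U$ in the metric $f^2g$. On $U$ we have $1-f=o(1)$ and $|\na f|^2=o(1)(1-f)$, and \eqref{star} holds with $\alpha^2$ in place of $a$.

Because $h\succ0$, we have $A\succeq0$ on $\partial U$. By \eqref{riccati} and \eqref{star} this persists along minimising curves. For real unit $y$, the same two formulae and the identity $f''=\na^2f(\nu,\nu)+|\na^\perp f|^2/f$ show that $m:=fA[y]-f'$ satisfies
$$m'\geq(m+f')^2-\alpha^2-2|\na f|^2 .$$
Hence $A\geq-(\alpha+o(1))g$ where $\rho\geq L$, whatever the initial value. A null vector $z=y+c\nu$ has $|g(y,y)|=|c|^2$, so by \eqref{elem},
$$-\na^2\rho[z]\geq-(\alpha+o(1))|c|^2-2|c|\,|df(z)|$$
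almost everywhere on $\{\rho\geq L\}$. On this set define
$$\chi:=2e^{-\beta(\rho-L)}\big(1+\Lambda(1-f)^2\big).$$
If $\Lambda\eta\leq1$, then because $-\na^2f\succeq0$ we have, with $C$ universal,
$$\chi^{-1}\na^2\chi[z]\geq\beta(\beta-\alpha-o(1))|c|^2-C|c|\,|df(z)|+\Lambda|df(z)|^2 .$$
We fix $\Lambda$ large enough to make this nonnegative, and then take $\eta$ small.

Let $\psi:=(\chi-\eta)_+^2/\chi$. This is a convex nondecreasing function of $\chi$, so it is semiconvex and two-convex. It exceeds $1$ where $\rho=L$, and vanishes where $\rho$ exceeds a universal constant. From $|\na\log\chi|\leq\beta+o(1)$ we obtain $|\na\psi|^2\leq(\beta^2+o(1))\psi(\psi+4\eta)$. Thus $\tilde f:=f-\psi$ satisfies
$$-\na^2\tilde f\succeq-\na^2f\succ0,\qquad|\na\tilde f|^2\leq(\beta^2+o(1))(1-\tilde f)<\la(1-\tilde f^2)$$
on $\{\tilde f\geq0\}$. If we use $\tilde f$ with the sphere of curvature $\la$, then $\tilde h\succeq h$ and $\tilde a>\la>\alpha^2$, so the warped product is PIC. These strict inequalities survive when we mollify $\psi$ and multiply it by a constant close to $1$ to make $0$ a regular value of $\tilde f$. Lemma \ref{cap} then rounds off the conical singularity along $\{\tilde f=0\}$.
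\end{proof}

\subsection{\emph{A priori} estimates, and a proof of Proposition \ref{limit}}

\emph{The approximating flows.} Fix $i$. Choose a smooth convex nondecreasing $\chi\geq0$ such that $\chi(\phi_i)$ vanishes on $B_{g_i}(p,r_i)$ and exceeds $1$ on $\partial\Om_i$. Put $f=1-\chi(\phi_i)-\ep e^{\phi_i}$. On $\{f\geq0\}$ we have $-\na^2f\succ0$ and $|\na f|^2\leq C_i(1-f)$, with $C_i$ independent of $\ep\in(0,1)$.

Since $g_i$ is PIC1, compactness gives $\ka_0>\max(C_i,i)$ such that $\Rm[z\wedge w]+\ka_0|g(z,w)|^2>0$ for all independent null $z,w$. By \eqref{value} and Lemma \ref{cap}, for generic $\ep$ we obtain a $\ka_0$-configuration. We choose $\ep$ last, as small as we need.

Now alternate rescaled versions of Lemmas \ref{stage} and \ref{inflate}, keeping the component of $p$. Stage $j$ starts with $\ka=\ka_j:=\la^j\ka_0$ and lasts for time $\de/\ka_j$. Summing geometric series, we find that $\ka\leq C/t$, and that $\sum\ka_j^{-1/2}\leq C(\ka_0^{-1/2}+\sqrt T)$ over the stages that begin before a given time $T$.

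Let $K_0:=1+\sup_{B_{g_0}(p,3)}|\Rm(g_0)|$. Fix $T$ small depending on $K_0$. Let $[0,T_i)\subset[0,T]$ be the maximal interval on which the construction is defined on $B_{g_0}(p,3)$ and satisfies $|\Rm|\leq K_0$ and $g(t)\geq g_0/4$ there. Until further notice $t<T_i$, $i$ is large, and $d$ denotes the $g(t)$-distance from $p$.

\emph{A barrier.} We claim that during stage $j$,
\begin{equation}\label{barrier}
q\leq\Theta:=2e^{-\sqrt{\ka_j}\,r(t)}\cosh(\sqrt{\ka_j}\,d),\qquad\text{where }r(t)\geq r_i-1 .
\end{equation}
Here $r(0)=r_i$, $r'=-C_1\sqrt{\ka_j}$ during stage $j$, and $r$ drops by $C_1\ka_j^{-1/2}$ at its end, for a large $C_1(n)$. The total decrease is at most $1$ if $T$ is small. The claim holds initially for small $\ep$.

Since $|\na q|\leq2f\sqrt\ka$, the function $\Theta$ increases along geodesics from $p$ faster than $q$ does wherever $f$ is small and $\Theta\geq\frac12$. So the claim can first fail only at a point $x$ of contact with $f(x)\geq c$. Along a minimal geodesic $\sigma$ from $p$ to $x$,
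$$\int h(\dot\sigma,\dot\sigma)=-\int\frac{f''}f\leq|\na\log f|(p)+|\na\log f|(x)\leq C\sqrt{\ka_j}.$$
Together with the curvature bound near $p$, Perelman's argument \cite[Lemma 8.3]{P} gives $\cl d\geq-C(d^{-1}+\sqrt{\ka_j})$ in the barrier sense. Thus $\cl\Theta>2\ka\Theta$ at $x$ for large $C_1$, contradicting \eqref{evol}. At the end of the stage, Lemma \ref{inflate} changes nothing in $\{d\leq r(t)-C_1\ka_j^{-1/2}\}$. The new $\Theta$ is larger than the old one on this set and is at least $1$ outside it. This proves \eqref{barrier}.

Consequently, on $\{d\leq\rho\}$ for any fixed $\rho$, we have $\ka^m(q+|\na f|)\to0$ uniformly as $i\to\infty$, for each $m$. In this region $g$ and $f$ do not jump between stages. Only $\ka$ does, and it enters \eqref{system} in a term of order zero. Shi's local derivative estimates for $N$, in the version that allows bounds on initial derivatives, therefore carry over from one stage to the next.

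\emph{Curvature bounds.} By \eqref{star}, the trace of $\Rm[\,\cdot\wedge\nu]+h$ over $\nu^\perp$ is nonnegative. Tracing \eqref{riccati}, we see that spheres for the metric $f^2g$ have $g$-mean curvature at most $(n-1)/s+C$ at arclength $s$ from their centre. This gives relative volume comparison. The volume near $p$ is bounded below, so every ball of radius $s\leq1$ centred in $\{d\leq\rho\}$ has volume at least $c(\rho)s^n$. We claim that
\begin{equation}\label{curvbd}
|\Rm|+|h|\leq C(\rho)\ka\qquad\text{on }\{d\leq\rho\}.
\end{equation}
If not, we pick points as in \cite[\S10.1]{P} and rescale so that the left-hand side is $1$ at these points, and at most $4$ on larger and larger backward parabolic neighbourhoods. After rescaling, $\ka\to0$ and $f\to1$ smoothly. The bases therefore subconverge to a complete nonflat Ricci flow with bounded curvature and Euclidean volume growth. It is WPIC1, because $\Rm[z\wedge w]+|g(w,w)|h[z]\geq0$ whenever $g(z,z)=g(z,w)=0$. Either it starts from a flat metric, which is impossible, or it is ancient. But a complete nonflat ancient WPIC1 flow of bounded curvature cannot have Euclidean volume growth \cite[Lemma 4.2]{BCW}. This proves \eqref{curvbd}.

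By Shi's estimates and interpolation with \eqref{barrier}, $h$ and all its derivatives tend to zero uniformly on $\{d\leq\rho\}$. There, $g(t)$ is a Ricci flow up to this error, and $|\Rm|\leq C(\rho)/t$. Because $f^5g$ is nonincreasing, each compact subset of $M$ remains in such a region. Chen's local estimate \cite[Theorem 3.1]{Chen} turns a bound $C/t$ and a local bound at $t=0$ into a uniform local curvature bound. Its proof by the maximum principle is unaffected by the error term, as are Shi's estimates.

We thus have uniform bounds on all derivatives of the curvature on compact subsets of $M$, down to $t=0$. In particular $T_i$ is bounded away from zero. After reducing $T$, a subsequence converges to a smooth WPIC1 Ricci flow on $M\times[0,T]$ starting at $g_0$.

\emph{Properties of the limit.} On bounded sets, \eqref{curvbd} and \cite[Lemma 8.3]{P} bound the time derivatives of the distance functions by $C(\rho)t^{-1/2}$. We let $d_t$ be a subsequential limit of these functions, and Part 1 follows. Part 2 is Bamler's inequality \cite[Theorem 3.5]{Ba}. It is proved by second variation along a minimal geodesic, so it holds for the approximations up to an error $o(1)$. For Part 3, take a pointed limit of the time-$t$ slices, and use \eqref{star} with $y$ real and $\ka\leq C/t$.

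For Part 4, follow a unit speed $g_i$-geodesic from $x$ to $\partial\Om_i$. While $d\leq r(t)-1$, its $g(t)$-speed is at most $f^{-5/2}\leq1+Ce^{d-r(t)}$. It must reach $d=r(t)-1$ before it reaches $\partial\Om_i$. Hence $d_{g_i}(x,\partial\Om_i)\geq r(t)-d(x)-C$. \qed

\section{Two-convex domains}\label{domains}

\subsection{Making the inequalities strict}

We will use the following nondegeneracy condition.
\begin{itemize}
\item[$(*)$] At some point $x_0$, there are no orthonormal $v,e_1,e_2$ for which both $v\wedge e_1$ and $v\wedge e_2$ lie in the kernel of $\Rm$.
\end{itemize}
It holds if $g_0$ is PIC1 at $x_0$. In dimension four it holds at any point where the curvature operator is WPIC1 but not nonnegative. To see this, suppose that $v\wedge e_1$ and $v\wedge e_2$ lie in the kernel, complete the frame with $e_3$, and consider
$$\xi=\alpha\,e_1\wedge e_2+\beta\,v\wedge e_3+\textstyle\sum_{k=1}^2(c_k\,e_k\wedge e_3+s_k\,v\wedge e_k).$$
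This bivector is simple and null, and so is one of the planes defining WPIC1, if $s_1c_2-s_2c_1$ and $s_1^2+s_2^2$ take certain values determined by $\alpha,\beta,c_1,c_2$. When $c_1^2+c_2^2\neq0$ we can solve for $s_1,s_2\in\mathbb C$. As $\Rm[\xi]$ does not depend on $s_1,s_2$, it follows by density that $\Rm\geq0$.

\begin{lemma}\label{strict}
Let $(M,g_0)$ be complete, noncompact and WPIC1, with $n\geq4$, and assume $(*)$. For each compact $\Om\subset M$ there exists $A>0$ as follows. We can find, near $\Om$, a PIC1 metric arbitrarily close to $g_0$ in $C^\infty$, and a smooth function arbitrarily close to $e^{A\hat b}$ in $C^0$ that is strictly two-convex for this metric.
\end{lemma}

\begin{proof}
Take $D\geq1$ with $\Om\cup\{x_0\}\subset B(p,D)$, and let $L\gg D$. From each point $x$ there is a ray $\sigma$ along which $\hat b$ increases at unit speed, so $\hat b(x)+s-d(\sigma(s),\cdot)$ supports $\hat b$ from below at $x$. Letting $s\to\infty$ and using \eqref{K2} in the index form, we see that $\hat b$ is locally semiconvex, with $|\na\hat b|=1$ and $\na^2\hat b\succeq0$ on $(\na\hat b)^\perp$ almost everywhere. By \eqref{elem}, $e^{A\hat b}$ is two-convex on $B(p,L)$ for large $A$. Its Laplacian has a positive lower bound there.

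Extend $g_0$ and $e^{A\hat b}$ from $B(p,L)$ to a metric and a Lipschitz function on a closed manifold. Run the Ricci flow $g(t)$ and the heat flow $\psi(t)$ for a short time. Then $|\na\psi|\leq C$, and $k:=\na^2\psi$ satisfies $|k|\leq Ct^{-1/2}$ and the Lichnerowicz heat equation. Let $k_1\leq\dots\leq k_n$ be its eigenvalues and $K_{ij}$ the sectional curvatures in an eigenframe. Then $\mu:=k_1+k_2$ satisfies, in the barrier sense,
\begin{equation}\label{lich}
\Box\mu\geq2K_{12}\mu+2\sum_{j\geq3}(K_{1j}+K_{2j})k_j .
\end{equation}
Let $\ell\geq0$ be the least number for which $\Rm+\ell\,\mathrm{Id}$ is WPIC1. By \eqref{wilking} and \eqref{lich}, $\Box\ell\leq C\ell$ and $\Box\mu_-\leq C\mu_-+C\ell t^{-1/2}$. Both $\ell$ and $\mu_-$ vanish initially on $B(p,L)$, the latter in the limit of mollified data. Gaussian upper bounds give
$$\ell+\mu_-\leq e^{-c_0L^2/t}\qquad\text{on }B(p,L/4)$$
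for all sufficiently small $t$, with $c_0>0$ universal.

Near $x_0$, at $t=0$, any sum $K(v,e_1)+K(v,e_2)$ that vanishes has positive time derivative, by \eqref{wilking} and $(*)$. So on a small ball about $x_0$, all these sums are at least $ct$ for small $t$. There we also have $k_n\geq\Delta\psi/n\geq c$, because $\Box\Delta\psi=2\langle\Ric,k\rangle\geq-Ct^{-1/2}$. Thus \eqref{lich} contains a source of size $ct$ on this ball. Gaussian lower bounds now give
$$\mu\geq m:=e^{-10D^2/t}\qquad\text{on }B(p,D)$$
for small $t$, if $L/D$ was chosen large enough.

Finally, consider $e^{-2m^2\psi}g(t)$. The Hermitian trace of $k$ over any complex plane is at least $\mu$. Up to a positive factor, the curvature of the new metric on the planes defining WPIC1 is therefore at least $m^3-Cm^4-\ell>0$. The Hessian of $\psi$ changes only by $O(m^2)$. Now let $t\downarrow0$.
\end{proof}

\subsection{Two-convex domains from volume growth}

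\begin{prop}\label{hull}
Let $M^4$ be complete and satisfy \eqref{K2}, with $V(R)/R^2\to\infty$. Then each compact set lies in the interior of a smooth compact domain with strictly two-convex boundary.
\end{prop}

Chen and Ma \cite[Theorem 1.4]{CM} enclose compact sets in $1$-handlebodies under this growth condition, but we need the geometric statement. The idea is to minimise total mean curvature among mean-convex domains. In dimension four, pushing the boundary outwards where two-convexity fails decreases this quantity. We will use a version with finite differences.

In this subsection $c$ and $C$ are universal, $|E|$ denotes volume, and $T_sZ$ is the open $s$-neighbourhood of $Z$. Let $K$ be a closed ball about $p$, of arbitrary radius. We can choose $b>1$ arbitrarily large, with $K\subset B(p,b)$ and
\begin{equation}\label{growth}
V(R)\geq(R/b)^2V(b)\qquad\text{for all }R\geq b .
\end{equation}
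Testing with the vector field $-d_x^{-4}\na d_x$, where $d_x$ is the distance from a point of $\partial B(p,2R)$, gives
\begin{equation}\label{iso}
|E|\leq CR\Per E\qquad\text{for }E\subset B(p,R).
\end{equation}
We need two preliminary lemmas. The first adapts Brendle's method \cite{BrSob}.

\begin{lemma}\label{totalH}
For each $\Lambda\geq1$ there is $c(\Lambda)>0$ such that every closed $C^1\cap W^{2,1}$ hypersurface $\Sigma$ bounding a subset of $B(p,\Lambda b)$ satisfies $\int_\Sigma|H|\geq c(\Lambda)b^{-1}\mathrm{Area}(\Sigma)$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is smooth and connected. Let $\ep$ be the mean value of $|H|$, and solve $\Delta_\Sigma u=\ep-|H|$. Put
$$u_s(y):=\min_{x\in\Sigma}\Big(\frac{d^2(x,y)}{2s}+u(x)\Big),\qquad R:=\Lambda b,\qquad t:=2mR,$$
with $m\geq1$. Each $y\in B(p,mR)$ is the point at time $t$ of a minimising geodesic $\exp_x(sv)$, where $v=\na u+\xi\nu$ and $|v|\leq1$.

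Vary the geodesic up to time $s$ by the three parallel fields starting tangent to $\Sigma$, and by the remaining parallel field multiplied by a linear function vanishing at $\Sigma$. By \eqref{K2}, the largest eigenvalue of $\Rm(\cdot,v,\cdot,v)$ is at most its trace. Its trace over every hyperplane is thus nonnegative, and the curvature terms have a favourable sign. We obtain
$$\Delta u_s\leq\frac1s+\Delta_\Sigma u+|H|=\frac1s+\ep .$$
This bounds the logarithmic $s$-derivative of the Jacobian of $(x,\xi)\mapsto\exp_x(sv)$. At $s=R$ that map is injective on the geodesics in question and has image in $B(p,2R)$. Hence $V(mR)\leq2me^{2mR\ep}V(2R)$. For $m$ large depending on $\Lambda$, \eqref{growth} and Bishop--Gromov force $2mR\ep\geq1$.
\end{proof}

\begin{lemma}\label{confine}
Let $b\leq D\leq R$ and $0\leq\tau\leq c/R$, and let $U\subset B(p,D)$ be open. If $E$ minimises $\Per E-\tau|E|$ among sets with $U\subset E\subset B(p,R)$, then $E\subset B(p,CD^3/b^2)$.
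\end{lemma}

\begin{proof}
By \eqref{iso} and comparison with $B(p,D)$, we have $\Per E\leq CV(D)/D$. It suffices to show that if $E\subset B(p,s)$, where $s\leq R$ is at least a large multiple of $D^3/b^2$, then $E\subset B(p,s/2)$. For such $s$, \eqref{growth} and Bishop--Gromov give $s\Per E\ll V(s)$.

Suppose that $y\in\partial E$ and $s/4\leq d(p,y)\leq s/2$. Then $B(y,s/20)$ is covered by normal geodesics from the smooth part of $\partial E$, on which $H=\tau$. Its volume is therefore at most $Cs\Per E$, contradicting Bishop--Gromov. So $\partial E$ misses this annulus. If $E$ met $\partial B(p,s/2)$, it would then contain a ball of radius $s/8$, contradicting \eqref{iso}. Hence $E\setminus B(p,s/2)$ is separated from the rest of $E$. By \eqref{iso}, removing it would lower the functional unless it is empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hull}]
\emph{Step 1: The functional.} By Lemma \ref{confine} we can choose first $D$ and then $R$, both universal multiples of $b$, with two properties. First, for $\tau=c/R$ and $U=B(p,2b)$, there is a minimiser $E_*\subset B(p,D-b)$. Second, for $\tau=0$ and $U\subset B(p,D+2b)$, all minimisers lie in $B(p,R/2)$. For compact $Z$ and $s>0$ put
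$$P_s(Z):=\min\{\Per E\ :\ T_sZ\subset E\subset B(p,R)\},\qquad P_0(Z):=\lim_{s\downarrow0}P_s(Z).$$
Consider
$$\mathcal J(Z):=P_1(Z)+\la P_b(Z)-(1+\la+\ep)P_0(Z)-\ep|Z|,$$
where now $\la=c/b$, and $\ep>0$ is small depending on $b$. In the Hausdorff topology, $P_1$ and $P_b$ are lower semicontinuous, while $P_0$ and volume are upper semicontinuous. So $\mathcal J$ has a minimiser $Z$ among compact sets with $K\subset Z\subset\overline B(p,D)$.

Let $E_s$ realise $P_s(Z)$, for $s=1,b$. Since $\Delta d(Z,\cdot)\leq3/d(Z,\cdot)$, the set $E_s$ is an almost minimiser of perimeter, with mean curvature $0\leq H\leq3/s$. In dimension four its boundary is therefore $C^1$, and $W^{2,m}$ for all $m<\infty$; see \cite{Maggi}. We take $E_s$ open.

The function $\rho_s:=d(\cdot,M\setminus E_s)$ is superharmonic in $E_s$. Let $\mu_s:=-\Delta\rho_s\geq0$. If $U\Subset E_s$ is open and $U\subset F\subset B(p,R)$, then minimality and the divergence theorem give
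\begin{equation}\label{calib}
\Per F\geq\Per(F\cap E_s)\geq\mu_s(U),
\end{equation}
with equality when $F=U=\{\rho_s>r\}$ for some $r>0$. So $\{\rho_b>b-1\}$ is outward minimising. It contains $T_1Z$, and by intersecting we may assume that it contains $E_1$.

We now replace $Z$ by the larger set $\{\rho_1\geq1\}$. We still have $T_sZ\subset E_s$ for $s=1,b$, so $\mathcal J$ does not increase. By \eqref{calib}, $P_0(Z)=\mu_1(Z)$.

\emph{Step 2: The new set $Z$ lies in $B(p,D)$.} Along the inward normals from $\partial E_1$, the area element at depth $r$ is at most $e^{-rH}$. By Lemma \ref{totalH},
$$P_1(Z)-P_0(Z)\geq\int_{\partial E_1}(1-e^{-H})\geq\frac14\int_{\partial E_1}H\geq\frac cbP_1(Z).$$
Using \eqref{iso}, we can thus choose $\la$ and $\ep$ so that $\mathcal J(Z)\geq\la P_b(Z)$. On the other hand $\mathcal J(Z)\leq\mathcal J(K)\leq P_1(K)+\la P_b(K)$. If $Z$ contained a point $y\notin B(p,D)$, then $B(y,b)\subset E_b\setminus E_*$. The minimality of $E_*$ would give
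$$P_b(Z)=\Per E_b\geq\Per(E_b\cap E_*)+\tau|E_b\setminus E_*|\geq P_b(K)+cV(b)/b .$$
Thus $cV(b)/b^2\leq P_1(K)\leq\Per T_1K$, which is false for large $b$. Hence $Z$ is a minimiser, and we are free to enlarge it.

\emph{Step 3: The first variation.} Fix $r>0$. Let $\Gamma$ be any compact set of points of $\{\rho_1=1\}$ that lie on shortest geodesics from $\partial E_1$ to $\{\rho_1=1+r\}$. At these points $Z$ has interior and exterior touching balls of fixed radii. So $\Gamma$ is rectifiable, and the outward normal $\nu$ is unique and Lipschitz on it. For almost every $y\in\Gamma$, let $J(s)$ be the Jacobian of $y\mapsto\exp_y(s\nu)$, and let $k_1\leq k_2\leq k_3$ be the principal curvatures of the parallel sets. Then $J'/J=H=k_1+k_2+k_3$.

Put $Z_t:=Z\cup\overline{T_t\Gamma}$. The set $Z_t\setminus Z$ contains the outward normal segments of length $t$, on which the absolutely continuous part of $\mu_1$ has density $H\geq0$. By \eqref{calib},
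$$P_0(Z_t)\geq P_0(Z)+t\int_\Gamma J'(0)+o(t),\qquad|Z_t|\geq|Z|+t\int_\Gamma1+o(t).$$
For $s=1,b$, the points of $T_sZ_t\setminus E_s$ lie within $t$ of $E_s$. As $t\downarrow0$ they accumulate only on $\Gamma_s:=\{\exp_y(s\nu):y\in\Gamma\}\cap\partial E_s$. Flowing $E_s$ along outward vector fields whose normal components approximate the indicator function of $\Gamma_s$ from above gives
$$P_s(Z_t)\leq P_s(Z)+t\int_{\Gamma_s}H+o(t).$$
By the area formula, the last integral equals the integral of $J'(s)$ over those $y\in\Gamma$ whose normal geodesic reaches $\Gamma_s$ with $J(s)>0$.

By \eqref{K2} and the Riccati equation, $H$ and $m:=k_1+k_2$ are nonincreasing along these geodesics. In particular $J'\geq0$ on $[0,s]$. Because $k_1k_2+k_3m\leq\frac14m^2+(H-m)m\leq Hm$, we have
$$J''=\big(2k_1k_2+2k_3m-\Ric(\nu,\nu)\big)J\leq2m(0)_+J',$$
and so $J'(s)\leq e^{2b\,m(0)_+}J'(0)$. Since $\mathcal J(Z_t)\geq\mathcal J(Z)$ and $\Gamma$ was arbitrary,
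$$(1+\la)e^{2b\,m(0)_+}J'(0)\geq(1+\la+\ep)J'(0)+\ep$$
almost everywhere. Thus $m(0)\geq m_0$ for some $m_0>0$ independent of $r$ and $y$.

\emph{Step 4: Smoothing.} The inward normal geodesics from a null subset of $\Gamma$ sweep out zero volume, and $m$ does not decrease inwards. So the level sets of $\rho_1$ satisfy $k_1+k_2\geq m_0$ almost everywhere in $\{\rho_1>1\}$. By \eqref{elem} and semiconcavity, $e^{-A\rho_1}$ is uniformly strictly two-convex on $\{\rho_1\geq2\}$ for large $A$. Mollifying, and taking a regular sublevel set, gives a domain as required that contains $\{\rho_1\geq4\}$. This set contains the ball about $p$ whose radius is $3$ less than that of $K$.
\end{proof}

\section{Completeness, and proofs of the theorems}\label{complete}

\subsection{Ruling out contracting cusps}

\begin{prop}\label{nocusp}
If $n=4$ and $V(R)/R^2\to\infty$, then the flow from Proposition \ref{limit} is complete.
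\end{prop}

In this subsection, balls and the volume $|\cdot|$ refer to $g_0$. Put
$$\ell(x,t):=\int_0^t\Sc(x,s)\,ds,$$
so that $dV_t=e^{-\ell}dV_0$. Call a ball $B$ \emph{$\ep$-alive} at time $t$ if $|B\cap\{\ell(\cdot,t)\leq1\}|\geq\ep|B|$. Balls that are alive cannot approach each other quickly, whatever the curvature:

\begin{lemma}\label{alive}
If $B=B(y,w)$ and $B'=B(y',w)$ are $\ep$-alive at a time $t\leq c\ep w^2$, then $d_t(y,y')\geq d_0(y,y')-Cw/\ep$.
\end{lemma}

\begin{proof}
Solve the heat equation on a smooth domain between $B(y,2w)$ and $B(y,3w)$, with zero boundary values, starting from a standard cut-off function equal to $1$ on $B$. Call the solution $\varphi$. Since $2\Ric\leq\Sc\,g$,
$$\frac d{ds}\int|\na\varphi|^2dV_s\leq-2\int(\partial_s\varphi)^2dV_s .$$
Hence $\int|\na\varphi|\,dV_s\leq C|B|/w$ and $\iint(\partial_s\varphi)^2dV_s\,ds\leq C|B|/w^2$. By Cauchy--Schwarz in time, there is a set $S\subset B$ with $|S|\geq\ep|B|/2$ on which $\ell\leq1$ and $\varphi\geq\frac12$ throughout $[0,t]$. Define $\varphi'$ and $S'$ likewise.

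By Proposition \ref{limit}, $u:=(d_s^2+w^2)^{1/2}$ satisfies $0\leq-\partial_su\leq C/w-(\Delta_x+\Delta_{x'})u$, and is $1$-Lipschitz in each variable with respect to $g(s)$. Integrating against $\varphi(x)\varphi'(x')\,dV_s\,dV_s\,ds$ gives
$$\int_{S\times S'}\big(u(0)-u(t)\big)\,dV_0\,dV_0\leq Ct|B||B'|/w .$$
So $u(0)-u(t)\leq Ct/(\ep^2w)\leq Cw/\ep$ for some pair of points in $B\times B'$.
\end{proof}

It remains to find enough balls that stay alive.

\begin{lemma}\label{survive}
There exist universal $\ep_0>0$ and $C<\infty$ as follows. Put $w_0^2=T/(c\ep_0)$, with $c$ as in Lemma \ref{alive}. If $|B(x,r)|\geq CTr^2$, then some ball of radius $w_0$, centred in $B(x,100r)$, is $\ep_0$-alive at time $T$.
\end{lemma}

\begin{proof}
Lemma \ref{split} gives a ball $B$ of radius $\rho$ with $W:=|B|/\rho^2\gg T$, a set $G\subset B$, and points $q_1,q_2,q_3$. On $G$ the vectors $v_k=\na d_0(q_k,\cdot)$ are almost orthonormal. They remain so with respect to $g(t)$ as long as $\ell$ is less than a small constant. The trace of $\Ric$ over any hyperplane is at least $\frac12\Sc$, so during this time $\Sc\leq C\sum_k\Ric(v_k,v_k)$. Since the metrics decrease, it follows that at all times
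\begin{equation}\label{three}
\min(\ell,1)\leq C\sum_k\big(1-|v_k|_{g(t)}\big)\qquad\text{on }G .
\end{equation}

Set $t_j=4^{-j}T$, $\ep_j=2^{-j/5}\ep_0$ and $w_j^2=t_j/(c\ep_j)$. We estimate the decrease of $\int_G(1-\ell)_+dV_0$ over $[t_{j+1},t_j]$, writing $\ep$ and $w$ for $\ep_j$ and $w_j$. Note that $w\leq\rho$, because $W\leq C\rho^2$. Cover $G$ with bounded overlap by balls $B_\alpha$ of radius $w$ centred in $G$. Each has volume at least $m:=c\min(w^4,w^3W/\rho)$.

Fix $t\in[t_{j+1},t_j]$, and let $U$ be the union of those $B_\alpha$ that are $\ep$-alive at time $t$. Let $\sigma$ be a minimal $g_0$-geodesic from $q_k$. Applying Lemma \ref{alive} to the first and last of these balls that $\sigma$ meets gives
$$\int_{\sigma\cap U}\big(1-|\dot\sigma|_{g(t)}\big)\leq Cw/\ep .$$
Integrate in polar coordinates about $q_k$, using Bishop's comparison and \eqref{three}, to obtain
\begin{equation}\label{thin}
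\int_{G\cap U}\min(\ell,1)\,dV_0\leq\frac{Cw}{\ep\rho}|B| .
\end{equation}

Let $a_\alpha(t):=\int_{G\cap B_\alpha}(1-\ell)_+dV_0$, which is nonincreasing. Say that $B_\alpha$ is \emph{in transition} while
$$\ep|B_\alpha|\leq a_\alpha(t)\leq a_\alpha(0)-\ep|B_\alpha| .$$
Outside this period $a_\alpha$ falls by at most $2\ep|B_\alpha|$. A ball in transition is $\ep$-alive, and contributes at least $\ep m$ to the integral in \eqref{thin}. So at most $Cw|B|/(\ep^2\rho m)$ balls are in transition at any time.

Petrunin \cite{Pe} proved that the integral of $\Sc$ over a unit ball, in a complete manifold with sectional curvature at least $-1$, is at most $C(n)$. We apply this at scale $\sqrt t$ in the manifold from Part 3 of Proposition \ref{limit}, where $B_\alpha$ is covered by $C(w/\sqrt t)^4$ balls of radius $\sqrt t$. This gives $-a_\alpha'(t)\leq Cw^4/t$. The total decrease over $[t_{j+1},t_j]$ is therefore at most
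$$C|B|\Big(\ep+\frac{w^5}{\ep^2\rho m}\Big)\leq C|B|\Big(\ep_j+\frac{w_j}{\ep_j^2\sqrt W}+\frac{w_j^2}{\ep_j^2W}\Big).$$
These terms decay geometrically in $j$. Their sum is less than $|B|/4$ if first $\ep_0$ and then $T/W$ are small. As $|G|\geq|B|/2$, a quarter of the volume of $B$ has $\ell(\cdot,T)\leq1$. One of the balls in the covering for $j=0$ is then $\ep_0$-alive.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nocusp}]
By Lemma \ref{survive} we may fix one ball of radius $w_0$ that is $\ep_0$-alive at time $T$. For large $R$ and any $x\in\partial B(p,R)$, Bishop--Gromov allows us to apply that lemma with $r=R/400$. This gives another such ball, centred within $R/4$ of $x$. By Lemma \ref{alive}, $d_T(p,x)\geq R/2-C'$, with $C'$ independent of $R$ and $x$. Since $d_{g(t)}\geq d_t\geq d_T$, every $g(t)$ is complete.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{higher}}

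\begin{proof}[Proof of Theorem \ref{higher}]
We use only $(*)$ and \eqref{proper}. Take $r_i\to\infty$, and let $\Om_i$ be the closure of the component of $\{\hat b<r_i+2\}$ containing $p$. It is compact by \eqref{proper}, and contains $B(p,r_i+2)$. Lemma \ref{strict} supplies $g_i$ and $\phi_i$ as required by Proposition \ref{limit}.

Following a ray along which $\hat b$ increases at unit speed, we have $d_{g_i}(x,\partial\Om_i)\leq r_i+3-\hat b(x)$ for $x\in\Om_i$, if $g_i$ is close enough to $g_0$. Parts 1 and 4 of the proposition then give $d_{g(t)}(p,x)\geq\hat b(x)-C$. By \eqref{proper}, $g(t)$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is closed we use Hamilton's flow, which preserves WPIC1 \cite{BS}. If the curvature operator is everywhere nonnegative we use \cite{CW}. We may therefore assume that $M$ is noncompact and that $(*)$ holds.

If $\liminf V(R)/R^2<\infty$, then \eqref{proper} holds by \cite[Theorem 1.10]{CM}, and the previous proof applies.

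Otherwise $V(R)/R^2\to\infty$. Proposition \ref{hull} gives strictly two-convex domains $\Om_i\supset B(p,r_i+2)$ with $r_i\to\infty$. Near $\partial\Om_i$ there is a strictly two-convex defining function. Composing it with a convex nondecreasing function gives a function on $\Om_i$ that vanishes on $B(p,r_i+1)$, is positive on $\partial\Om_i$, and is two-convex for every metric close to $g_0$. Take such a metric $g_i$ from Lemma \ref{strict}, and add a small multiple of the strictly two-convex function from that lemma to obtain $\phi_i$. Proposition \ref{limit} now gives a WPIC1 Ricci flow starting at $g_0$, and Proposition \ref{nocusp} shows that it is complete.
\end{proof}

\appendix

\section{Closing up the warped product}

\begin{lemma}\label{cap}
Let $g$ and $f<1$ be smooth near the compact set $\{f\geq0\}$, with $0$ a regular value. Suppose that on this set $g$ is PIC, $-\na^2f\succ0$ and $|\na f|^2<\ka(1-f^2)$. Suppose also that $g+f^2\ga$ is PIC where $f>0$. Then for each $\ep>0$ we can obtain a $\ka$-configuration by modifications within $\{f<\ep\}$ that do not increase $f$.
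\end{lemma}

\begin{proof}
Give the base the metric $g':=g-df\otimes df/\ka$, and take its product with $\R^3$. The warped product is then the hypersurface $\{f(x)=\sqrt\ka|y|\}$. Choose a smooth even positive function $\varphi_1$ with $\varphi_1''>0$ on $(-1,1)$ and $\varphi_1(s)=\sqrt\ka|s|$ for $|s|\geq1$. Put $\varphi(s)=\tau\varphi_1(s/\tau)$ and $N_\tau:=\{f(x)=\varphi(|y|)\}$. This is a smooth closed hypersurface, with second fundamental form
$$\mathrm{II}=\frac{D+k}{(|df|_{g'}^2+\varphi'^2)^{1/2}},\qquad D:=\na^2\varphi(|y|)\geq0,\qquad k:=\frac{-\na^2f}{1-|\na f|^2/\ka}.$$

Let $\tau\to0$, and consider unit null vectors $z$ tangent to $N_\tau$, at points with $|y|\leq\tau$, for which $D[z]$ stays bounded. Their components tangent to the spheres in $\R^3$ tend to zero, since $\varphi'/|y|\geq c/\tau$. Their radial components $z^r$ satisfy $df(z)=\varphi'z^r$. Along a subsequence, either $\varphi'\to\sqrt\ka$, or else $\varphi''\to\infty$ and $z^r\to0$. In both cases $\sqrt\ka\,z^r-df(z)\to0$, so the projections to the base converge to unit $g$-null vectors, on which $k$ is positive. It follows that for small $\tau$ we have $\mathrm{II}[z]\geq c>0$ for \emph{all} unit null $z$ in this region.

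By the Gauss equation, the curvature of an isotropic plane is its ambient curvature, which is bounded, plus the determinant of the Hermitian form $\mathrm{II}$ on it. Consider a sequence of such planes as $\tau\to0$. If $D$ is unbounded on them, the curvature tends to $+\infty$ along a subsequence. Otherwise they subconverge to a $g$-isotropic plane, and their curvatures have lower limit at least
$$\Rm_{g'}+\frac{\det k}{|df|^2_{g'}+\ka}$$
evaluated on that plane. By the Gauss equation for the graph of $f/\sqrt\ka$, this is the curvature of $g$, which is positive. So $N_\tau$ is PIC for small $\tau$.

In the modified region $a\geq c/\tau^2\geq\ka$. Finally, a Morse perturbation of $-f$ has critical points only of index $0$ and $1$. So the base is a $1$-handlebody, and $N_\tau$ has the same, free, fundamental group.
\end{proof}

\section{Finding three directions}

The following is an application of Cheeger--Colding theory \cite{CC}, in the spirit of the rescaling theorem of Kapovitch and Wilking \cite{KW}. Call $B(x,r)$ \emph{$(k,\de)$-split} if $B(x,r/\de)$ is $\de r$-close, in the pointed Gromov--Hausdorff sense, to a ball in a product $\R^k\times X$.

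\begin{lemma}\label{split}
Let $M^4$ be complete and noncompact, with $\Ric\geq0$. Given $B(x,r)$, there exist a ball $B=B(x',\rho)\subset B(x,100r)$, a set $G\subset B$ with $|G|\geq|B|/2$, and points $q_1,q_2,q_3$ at distance between $2\rho$ and $C\rho$ from $x'$, such that:
\begin{enumerate}
\item $|B|/\rho^2\geq c|B(x,r)|/r^2$;
\item $|B(y,s)|\geq c\min(s^4,s^3|B|/\rho^3)$ for all $y\in G$ and $s\leq\rho$;
\item on $G$, the vectors $\na d(q_k,\cdot)$ have mutual inner products at most $\frac1{100}$ in absolute value.
\end{enumerate}
The constants $c$ and $C$ are universal.
\end{lemma}

\begin{proof}
We claim that for $1\leq k\leq3$ and $\de'>0$ there exist $\de,c>0$ as follows. Suppose $B(x',\rho)$ is $(k,\de)$-split. Then for all $y$ in a subset with nine tenths of its volume there is $\rho_y\in(0,\rho]$ such that
\begin{equation}\label{density}
|B(y,s)|\geq c(s/\rho)^k|B(x',\rho)|\qquad\text{for }\rho_y\leq s\leq\rho,
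\end{equation}
and $B(y,5\rho_y)$ contains a $(k+1,\de')$-split ball of radius $c\rho_y$.

Take a harmonic almost splitting map $u$ to $\R^k$ on a much larger ball about $x'$. By the maximal function inequality, for all $y$ outside a small subset of $B(x',\rho)$, the map $u$ is almost splitting about $y$ at every smaller scale. At each such scale, the ball about $y$ is then close to a ball in some $\R^k\times X$, with $u$ as the first coordinate. Let $\rho_y$ be the supremum of those $s\leq\rho$ for which some $y'$ satisfies
$$s\leq d(y,y')\leq2s\qquad\text{and}\qquad|u(y)-u(y')|\leq\tfrac12d(y,y').$$
It is positive because $k<4$. At scale $\rho_y$ the factor $X$ contains a segment of length comparable to $\rho_y$. The almost splitting theorem, applied at its midpoint, gives the $(k+1,\de')$-split ball.

From the balls $B(y,s)$ that violate \eqref{density}, select a disjoint Vitali family $B(y_l,s_l)$. For small $c$, doubling gives $s_l<\rho/10$. By the definition of $\rho_y$, we have $|u(y_l)-u(y_m)|\geq\frac12(s_l+s_m)$ for $l\neq m$. Hence $\sum s_l^k\leq C\rho^k$, and the points violating \eqref{density} have total volume at most $Cc|B(x',\rho)|$. This proves the claim.

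Choose $\de_4\gg\de_3\gg\de_2\gg\de_1$ accordingly. About the midpoint of a segment in $B(x,r)$ there is a $(1,\de_1)$-split ball of radius $cr$. Apply the claim with $k=1$ and then with $k=2$. Because $k\leq2$, each application reduces the ratio of volume to squared radius by at most a universal factor. We arrive at a $(3,\de_3)$-split ball $B$ satisfying Part 1.

Now apply the claim with $k=3$. A $(4,\de_4)$-split ball has almost Euclidean volume \cite{Co}, so Bishop--Gromov gives $|B(y,s)|\geq cs^4$ for $s\leq\rho_y$. Together with \eqref{density}, this proves Part 2. Finally, take $q_k$ a large fixed multiple of $\rho$ along the three axes. If $\de_3$ is small, the gradients of the distances from these points are almost orthonormal in $L^2(B)$ \cite{CC}. Discarding a further small set gives Part 3.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} R. H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background.} arXiv:2008.07093.
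\bibitem{BCW} R. H. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions.} Invent. Math. {\bf 217} (2019).
\bibitem{BK} R. H. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities.} Acta Math. {\bf 228} (2022).
\bibitem{Br08} S. Brendle, \emph{A general convergence result for the Ricci flow in higher dimensions.} Duke Math. J. {\bf 145} (2008).
\bibitem{Br19} S. Brendle, \emph{Ricci flow with surgery on manifolds with positive isotropic curvature.} Ann. of Math. {\bf 190} (2019).
\bibitem{BrSob} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature.} Comm. Pure Appl. Math. {\bf 76} (2023).
\bibitem{BS} S. Brendle and R. Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms.} J. Amer. Math. Soc. {\bf 22} (2009).
\bibitem{BT} S. Brendle and R. Tsiamis, \emph{Ricci flow on manifolds with positive isotropic curvature in all dimensions.} arXiv:2610.02325.
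\bibitem{CW} E. Cabezas-Rivas and B. Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion.} J. Eur. Math. Soc. {\bf 17} (2015).
\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products.} Ann. of Math. {\bf 144} (1996).
\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow.} J. Differential Geom. {\bf 82} (2009).
\bibitem{CM} H. Chen and L. Ma, \emph{Non-negative second intermediate Ricci curvature and the smooth topology of open manifolds.} arXiv:2612.49800.
\bibitem{Co} T. H. Colding, \emph{Ricci curvature and volume convergence.} Ann. of Math. {\bf 145} (1997).
\bibitem{GW} R. E. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions.} Ann. Sci. \'Ecole Norm. Sup. {\bf 12} (1979).
\bibitem{Ha} R. Haslhofer, \emph{Uniqueness and stability of singular Ricci flows in higher dimensions.} Proc. Amer. Math. Soc. {\bf 150} (2022).
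\bibitem{HL} F. He and M.-C. Lee, \emph{Weakly PIC1 manifolds with maximal volume growth.} arXiv:1811.03318.
\bibitem{Ho} R. Hochard, \emph{Th\'eor\`emes d'existence en temps court du flot de Ricci pour des vari\'et\'es non-compl\`etes, non-\'effondr\'ees, \`a courbure minor\'ee.} Thesis, Bordeaux (2019).
\bibitem{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below.} arXiv:1105.5955.
\bibitem{KL} B. Kleiner and J. Lott, \emph{Singular Ricci flows I.} Acta Math. {\bf 219} (2017).
\bibitem{Lai1} Y. Lai, \emph{Ricci flow under local almost non-negative curvature conditions.} Adv. Math. {\bf 343} (2019).
\bibitem{Lai2} Y. Lai, \emph{Producing 3D Ricci flows with nonnegative Ricci curvature via singular Ricci flows.} Geom. Topol. {\bf 25} (2021).
\bibitem{LT} M.-C. Lee and P. M. Topping, \emph{Manifolds with PIC1 pinched curvature.} arXiv:2211.07623.
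\bibitem{Maggi} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems.} Cambridge University Press (2012).
\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications.} arXiv:math/0211159.
\bibitem{Pe} A. Petrunin, \emph{An upper bound for the curvature integral.} St. Petersburg Math. J. {\bf 20} (2009).
\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds.} J. Differential Geom. {\bf 30} (1989).
\bibitem{ST} M. Simon and P. M. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces.} Geom. Topol. {\bf 25} (2021).
\bibitem{Tcpt} P. M. Topping, \emph{Remarks on Hamilton's Compactness Theorem for Ricci flow.} arXiv:1110.3714.
\bibitem{TPIC1} P. M. Topping, \emph{Ricci flow and PIC1.} arXiv:2309.00596.
\bibitem{W} B. Wilking, \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities.} J. Reine Angew. Math. {\bf 679} (2013).
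\end{thebibliography}
\end{document}
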